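# No P-points in a ccc extension, and Isbell's problem with a large dominating number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a ccc forcing extension of $L$ in which every nonprincipal ultrafilter on $\omega$ is Tukey-top and there are no nowhere dense ultrafilters, hence no P-points. This answers a problem of Hart and van Mill. The same conclusions are consistent with $\operatorname{add}(\mathcal M)=\operatorname{cof}(\mathcal M)=\lambda$ and $\mathfrak c=\kappa$ for any uncountable regular $\lambda<\kappa$. In particular, the nonexistence of P-points is consistent with $\mathfrak d>\aleph_1$.

## 1. Introduction

All ultrafilters are nonprincipal and on $\omega$. An ultrafilter $W$ is:

- a *P-point* if every countable subfamily has a pseudointersection in $W$;
- *nowhere dense* if every map $\omega\to2^\omega$ sends some member of $W$ to a nowhere dense set;
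- *Tukey-top* if it has $\mathfrak c$ members, no infinitely many of which have intersection in $W$.

P-points are nowhere dense and are not Tukey-top; see [DT, M] for the Tukey theory.

Isbell [I] constructed a Tukey-top ultrafilter and asked whether there must be others. Motivated by this problem, Benhamou and Wu [BW] gave new constructions of Tukey-top ultrafilters from guessing principles. The strongest nonexistence results known are the following.

- Shelah proved that there may be no P-points [W], and even no nowhere dense ultrafilters [S].
- Chodounský and Guzmán [CG] obtained models without P-points in which $\mathfrak c$ is arbitrarily large. A short proof appears in [CGV].
- Cancino-Manríquez and Zapletal [CZ] solved Isbell's problem. In their models every ultrafilter is Tukey-top, none is nowhere dense, and $\mathfrak c$ can be arbitrarily large.

These constructions rest on countable supports. As far as I know, every previous model without P-points satisfies $\mathfrak d=\aleph_1$. On the other side, P-points exist if $\mathfrak d=\mathfrak c$ (Ketonen [K]), and after adding fewer than $\aleph_\omega$ random reals to a model of CH (Dow and Guzmán [DG]). Hart and van Mill [HvM, Problem 50] ask whether some ccc extension of $L$ has no P-points.

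We answer this question and remove the restriction $\mathfrak d=\aleph_1$. We use a colouring $\rho:[\kappa]^2\to\lambda$ with the following property, of the kind studied by Galvin and Shelah.

> $(*)$ Given $\xi<\lambda$ and $\lambda^+$ pairwise disjoint nonempty countable subsets of $\kappa$, there are two of them, $A$ and $A'$, such that $\rho(r,r')=\xi$ for all $r\in A$ and $r'\in A'$.

**Theorem 1.** Let $\lambda<\kappa$ be uncountable regular cardinals with $\lambda^{\aleph_0}=\lambda$ and $\kappa^{\aleph_0}=\kappa$, and suppose $\rho$ satisfies $(*)$. There is a ccc (indeed Knaster) forcing which forces
$$\operatorname{add}(\mathcal M)=\operatorname{cof}(\mathcal M)=\lambda,\qquad\mathfrak c=\kappa,$$
and adds a sequence $\langle x_m:m<\omega\rangle$ in $2^\kappa$ with the following property.

> $(\dagger)$ For every ultrafilter $W$ there is $Z\subseteq\kappa$ with $|Z|\le\lambda$ such that $\{m:x_m{\restriction}A\in N\}\notin W$ whenever $A\subseteq\kappa\setminus Z$ is countably infinite and $N\subseteq2^A$ is nowhere dense.

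Consequently, in the extension every ultrafilter is Tukey-top, and there are no nowhere dense ultrafilters and no P-points.

By Lemma 3 below, this gives:

**Corollary 2.** Let $\lambda<\kappa$ be uncountable and regular.

1. If $V=L$ and $\kappa=\lambda^+$, the conclusions of Theorem 1 hold in a ccc extension.
2. If GCH holds, they hold in a cofinality-preserving extension.

Thus, as far as regular values of $\mathfrak d$ and $\mathfrak c$ are concerned, Ketonen's theorem is optimal.

The idea of obtaining Tukey-topness from nowhere dense subsets of a Cantor cube comes from [CZ]. Our forcing is different. We build a chain of Boolean algebras $\langle B_\xi:\xi\le\lambda\rangle$ whose inclusions are not complete embeddings. Only predense sets with a "local" support are preserved, and more sets become local as $\xi$ grows. Just before the union of two supports becomes local, we force potential counterexamples to $(\dagger)$ living on them to be almost disjoint. Property $(*)$ ensures that every ultrafilter violating $(\dagger)$ would contain such a pair.

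## 2. The colouring

**Lemma 3.** Assume GCH, and let $\lambda<\kappa$ be uncountable and regular. A colouring satisfying $(*)$ exists:

1. if $\kappa=\lambda^+$ and $\diamondsuit(\{\delta<\kappa:\operatorname{cf}\delta=\lambda\})$ holds, as it does in $L$;
2. after forcing with the partial functions $[\kappa]^2\to\lambda$ of size $<\lambda$.

*Proof.* (1) We construct $e_\delta:\delta\to\lambda$ for $\delta<\kappa$, so that for $\beta<\delta$ the functions $e_\delta{\restriction}\beta$ and $e_\beta$ differ at fewer than $\lambda$ points. At successors extend arbitrarily. At a limit $\delta$, take a continuous increasing cofinal sequence $\langle\delta_i:i<\operatorname{cf}\delta\rangle$ starting at $0$, and use $e_{\delta_{i+1}}$ on $[\delta_i,\delta_{i+1})$.

Suppose that $\operatorname{cf}\delta=\lambda$ and that the diamond guess codes a sequence $\langle A_i:i<\delta\rangle$ of nonempty countable subsets of $\delta$, each lying entirely below all later ones. Choose a cofinal subsequence of length $\lambda$. Modify $e_\delta$ on its union so that each $\xi<\lambda$ is the constant value on $\lambda$ of its terms. This changes fewer than $\lambda$ values below any $\beta<\delta$.

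Put $\rho(\alpha,\beta)=e_\beta(\alpha)$ for $\alpha<\beta$. Any family as in $(*)$ contains an increasing sequence $\langle A_i:i<\kappa\rangle$. Take $\delta$ at which $\langle A_i:i<\delta\rangle$ is guessed. All $e_\beta{\restriction}\delta$ with $\beta\in A_\delta$ agree with $e_\delta$ outside one set of size $<\lambda$. So some $A_i$ with $i<\delta$, together with $A_\delta$, is as required.

(2) The forcing is ${<}\lambda$-closed and $\lambda^+$-cc. Given a name for a family as in $(*)$, choose conditions $q_\alpha$, for $\alpha<\lambda^+$, below a given condition, with $q_\alpha$ deciding the $\alpha$th set to be $A_\alpha$. Choose $N_\alpha\supseteq A_\alpha$ of size $<\lambda$ with $\operatorname{dom}q_\alpha\subseteq[N_\alpha]^2$. We may assume that the $N_\alpha$ form a $\Delta$-system and that the $q_\alpha$ are pairwise compatible. The $A_\alpha$ are then pairwise disjoint, so two of them, $A_\alpha$ and $A_\beta$, miss the root. Extend $q_\alpha\cup q_\beta$ by giving colour $\xi$ to all pairs between them. ∎

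The forcing in (2) adds no countable sequences, so the cardinal arithmetic required by Theorem 1 holds in both cases. From now on fix $\lambda,\kappa,\rho$ as in that theorem.

## 3. The framework

### Column maps and supports

Call the elements of $\kappa$ *rows*, and let $\Omega=\omega^{\kappa\times\omega}$. The $m$th *column* of $y\in\Omega$ is $y(\cdot,m)$.

For finite $E\subseteq\kappa$, a *column map on $E$* is a map $\theta:\Omega\to\Omega$ given by functions $\theta_m:\omega^E\to\omega^E$. It applies $\theta_m$ to the $E$-part of the $m$th column and changes nothing else. It acts in the same way on $\omega^{D\times b}$ for $D\supseteq E$ and $b<\omega$. Let $\Gamma_E$ be the group of bijective column maps on $E$, and let $\Gamma=\bigcup_E\Gamma_E$. Write $\theta=_C\theta'$ if $\theta y$ and $\theta'y$ agree on $C\times\omega$ for all $y$.

Our Boolean algebras need not be complete, and $B^+$ denotes $B\setminus\{0\}$. Each carries a right action $a\mapsto a^g$ of $\Gamma$ by automorphisms. A set $C\subseteq\kappa$ *supports* $a$ if $a^g=a$ whenever $g=_C\mathrm{id}$. The elements supported by $C$ form a subalgebra. If $C$ supports $a$, then:

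- $g=_Cg'$ implies $a^g=a^{g'}$;
- for $h\in\Gamma_E$, the set $C\cup E$ supports $a^h$, since $g=_{C\cup E}\mathrm{id}$ implies $hg=_Ch$.

A set $C\subseteq\kappa$ is *$\xi$-small* if it is countable and all its pairs have colour $<\xi$. It is *$\xi$-local* if it is the union of a $\xi$-small set and a finite set. An element of an algebra is $\xi$-local if it has a $\xi$-local support. A set of elements is $\xi$-local if its members have a common $\xi$-local support.

Let $B_0$ be the algebra of subsets of $\Omega$ that depend on finitely many coordinates, with $a^g=g^{-1}[a]$.

### Links and types

A *pattern* is a nonempty finite partial function $\nu$ from $\kappa$ to $2$. Put
$$[\nu,m]=\{y:\ y(r,m)\equiv\nu(r)\pmod 2\text{ for all }r\in\operatorname{dom}\nu\}\in B_0.$$

Let $\xi<\lambda$ be even (limit ordinals are even). A *$\xi$-link*, or link of colour $\xi$, is a pair $(\nu_0,\nu_1)$ of patterns with disjoint domains such that all pairs between the domains have colour $\xi$. The members of the two domains are the rows of the link. A column *obeys* the link if its parities extend $\nu_0$ or extend $\nu_1$. A set of rows *straddles* the link if it meets both domains. Note that a $\xi$-small set straddles no link of colour $\ge\xi$.

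A set of links is *coherent* if any two that share a row have the same colour and assign that row the same parity. A *type* is a tuple $\tau=(b,v,L,u)$, where:

- $b<\omega$ is its *height*, and $v\in\omega^{\kappa\times b}$;
- $L$ is a finite coherent set of links;
- $u:\lambda\to\omega^{<\omega}$, whose values are called *stems*.

Put $\theta\tau=(b,\theta v,L,u)$. A set of rows is *$\xi$-free* in $\tau$ if it contains no row of a link in $L$ of colour $<\xi$.

A *specification on $E$ in $[\gamma,\delta)$* is a finite set of assertions, satisfied simultaneously by some type, of the following forms:

- "$\ell\in L$", where $\ell$ has its rows in $E$ and its colour in $[\gamma,\delta)$;
- "$u(\eta)=s$", where $\eta\in[\gamma,\delta)$;
- "$r$ is $\eta$-free", where $r\in E$ and $\eta\le\delta$.

Specifications say nothing about $b$ or $v$. We will use the following observation.

> **(S)** If $Q$ is a specification on $E$ in $[\eta,\delta)$, and $Q'$ is a specification in $[\gamma,\eta)$ asserting that $E$ is $\eta$-free, then $Q\cup Q'$ is satisfiable.

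Indeed, the links of $Q'$ avoid $E$, and the links of $Q$ have colours too large to violate $Q'$.

### The inductive requirements

We construct a continuous increasing chain $\langle B_\xi:\xi\le\lambda\rangle$ of Boolean algebras of size $\kappa$, with compatible $\Gamma$-actions. For each type $\tau$ we also construct a proper filter $\mathcal F^\xi_\tau$ on $B_\xi$. This filter depends only on $b$, $v$, $u{\restriction}\xi$ and the links of colour $<\xi$. We start with
$$\mathcal F^0_\tau=\{a\in B_0:\text{every }y\supseteq v\text{ belongs to }a\}.$$

Let $\gamma\le\delta$ and $p\in B_\delta^+$. Let $F\subseteq\kappa$ be finite, and let $Z\subseteq\kappa$ be countable with no pair of colour in $[\gamma,\delta)$. A *reduction of $p$ from $\delta$ to $\gamma$ over $(F,Z)$* is a tuple $(\bar p,E,\theta,Q)$ such that:

- $\bar p\in B_\gamma^+$, and $E\supseteq F$ is finite;
- $\theta$ is a column map on $E$ that changes no row of $F\cup Z$;
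- $Q$ is a specification on $E$ in $[\gamma,\delta)$ asserting that $F$ is $\delta$-free;
- for all types $\tau$ of sufficiently large height that satisfy $Q$ and in which $E$ is $\gamma$-free,
$$\bar p\in\mathcal F^\gamma_\tau\ \Longrightarrow\ p\in\mathcal F^\delta_{\theta\tau}.$$

Enlarging $E$, or shrinking $\bar p$ within $B_\gamma^+$, gives another reduction. Reductions also compose. Suppose $(p',E,\theta,Q)$ reduces $p$ from $\delta$ to $\eta$ over $(F,Z)$, and $(p'',E',\theta',Q')$ reduces $p'$ from $\eta$ to $\gamma$ over $(E,Z)$. By (S), the tuple $(p'',E',\theta\theta',Q\cup Q')$ reduces $p$ from $\delta$ to $\gamma$ over $(F,Z)$.

We maintain the following for all $\eta\le\xi$.

- **(I1)** $B_\xi$ is generated by its $\xi$-local elements.
- **(I2)** Every $\eta$-local predense subset of $B_\eta$ is predense in $B_\xi$.
- **(I3)** If $E$ is $\xi$-free in $\tau$ and $g\in\Gamma_E$, then $a^g\in\mathcal F^\xi_\tau\iff a\in\mathcal F^\xi_{g\tau}$.
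- **(I4)** If $a\in\mathcal F^\eta_\tau$ has an $\eta$-local support straddling no link of $\tau$ with colour in $[\eta,\xi)$, then $a\in\mathcal F^\xi_\tau$.
- **(I5)** Every $p\in B_\xi^+$ has a reduction from $\xi$ to $\eta$ over every permitted pair $(F,Z)$.

These hold for $\xi=0$. They have three consequences that we use repeatedly.

First, $\mathcal F^0_\tau\subseteq\mathcal F^\xi_\tau$ by (I4), since $\mathcal F^0_\tau$ is generated by elements supported by single rows.

Second, reducing to stage $0$ over $(F,\emptyset)$ gives:

> **(D)** For $p\in B_\xi^+$ and finite $F$, there are types $\tau$ of arbitrarily large height in which $F$ is $\xi$-free and $p\in\mathcal F^\xi_\tau$.

Third, call $p$ *$(\eta,F)$-tame* if it is a finite meet of elements of $B_\eta$, each having a support $C$ such that $C\setminus F$ is $\eta$-small. By (I1), every element of $B_\eta$ is a finite join of $(\eta,F)$-tame elements, for some finite $F$. By (I4):

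> **(T)** If $p\in\mathcal F^\eta_\tau$ is $(\eta,F)$-tame, $\eta\le\xi$, and $F$ is $\xi$-free in $\tau$, then $p\in\mathcal F^\xi_\tau$.

## 4. The construction

Since reductions compose, at a successor step it suffices to verify (I5) from $\xi+1$ to $\xi$. Each step adds at most $\kappa^{\aleph_0}=\kappa$ generators.

### 4.1. Limit stages

For a limit $\delta$, let $B_\delta=\bigcup_{\xi<\delta}B_\xi$. Let $\mathcal F^\delta_\tau$ consist of the elements that belong to $\mathcal F^\xi_\tau$ for all sufficiently large $\xi<\delta$. Requirements (I1)–(I4) are inherited.

Given $p\in B_\eta^+$ with $\eta<\delta$, choose a finite $E\supseteq F$ and a nonzero $(\eta,E)$-tame $p'\le p$. By (T),
$$(p',\,E,\,\mathrm{id},\,\{E\text{ is }\delta\text{-free}\})\tag{1}$$
reduces $p$ from $\delta$ to $\eta$. As $\eta$ can be taken arbitrarily large below $\delta$, composition gives (I5).

### 4.2. From $\xi$ to $\xi+1$, for odd $\xi$

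We use Hechler forcing restricted to locally named functions. A *$\xi$-local name* for a member of $\omega^\omega$ is a $\xi$-local matrix $f=\langle a_{m,k}:m,k<\omega\rangle$ in $B_\xi$ such that, for each $m$, the elements $a_{m,k}$ are pairwise disjoint and form a predense set. We read $a_{m,k}$ as "$f(m)=k$". The group $\Gamma$ permutes these names.

In the extension by $B_\xi$, let $\mathbb D$ consist of the Hechler conditions $(s,f)$ in which $f$ is a finite maximum of values of $\xi$-local names. Let $\dot z_\xi$ name the generic real. The iteration $B_\xi*\dot{\mathbb D}$ has a dense set of conditions given by an element of $B_\xi^+$, a stem and finitely many local names. So $\Gamma$ acts on its completion, fixing $\dot z_\xi$.

Let $B_{\xi+1}$ be the subalgebra generated by $B_\xi$ and the elements
$$[\![s\subseteq\dot z_\xi]\!],\qquad e(f,n)=[\![\forall m\ge n\ \ f(m)\le\dot z_\xi(m)]\!].$$
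We have $e(f,n)^g=e(f^g,n)$, so the new generators are $\xi$-local. The elements
$$a\wedge[\![s\subseteq\dot z_\xi]\!]\wedge\bigwedge_{j<k}e(f_j,|s|),\qquad a\in B_\xi^+,\tag{2}$$
are nonzero and form a dense set.

Let $\mathcal F^{\xi+1}_\tau$ be generated by $\mathcal F^\xi_\tau$, by $[\![u(\xi)\subseteq\dot z_\xi]\!]$, and by all $e(f,|u(\xi)|)$. This filter is proper, and its set of new generators is $\Gamma$-invariant. Requirements (I1)–(I4) follow. If (2) lies below $p$, then
$$(a,\ F,\ \mathrm{id},\ \{u(\xi)=s,\ F\text{ is }(\xi+1)\text{-free}\})$$
is a reduction of $p$. This proves (I5).

### 4.3. From $\xi$ to $\xi+1$, for even $\xi$

This is the main step. Write $B=B_\xi$ and $\mathcal F_\tau=\mathcal F^\xi_\tau$.

A *demand* is a tuple $d=(C_0,\mathcal O_0,C_1,\mathcal O_1)$ such that:

- $C_0$ and $C_1$ are $\xi$-small, and $C_0\cup C_1$ is $(\xi+1)$-small;
- $\mathcal O_i$ is a countable set of pairs $(c,\nu)$, where $c\in B$ is supported by $C_i$ and $\nu$ is a pattern with domain contained in $C_i$;
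- for each $i<2$ and finite $F$, the set $\{c:(c,\nu)\in\mathcal O_i,\ \operatorname{dom}\nu\cap F=\emptyset\}$ is predense in $B$;
- $(\nu_0,\nu_1)$ is a $\xi$-link whenever $\nu_0$ occurs in $\mathcal O_0$ and $\nu_1$ occurs in $\mathcal O_1$.

Each $\mathcal O_i$ names a dense open set. We will force the parities of almost every column into at least one of these two open sets.

A *promise* is a symbol $\langle d,g,n\rangle$ with $d$ a demand, $g\in\Gamma$ and $n<\omega$. We identify $\langle d,g,n\rangle$ with $\langle d,g',n\rangle$ when $g=_{C_0\cup C_1}g'$. Put $\langle d,g,n\rangle^h=\langle d,gh,n\rangle$. If $g\in\Gamma_E$, this promise is supported by the $(\xi+1)$-local set $C_0\cup C_1\cup E$.

For a type $\tau$ of height $b$, let $\Phi_\tau$ consist of the following objects.

**Elements.** Every $a\in\mathcal F_\tau$ having a $\xi$-local support that straddles no $\xi$-link of $\tau$.

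**Promises.** Every $\langle d,g,n\rangle$ with $n\le b$ that has a representative $g\in\Gamma_{E_g}$, with $E_g$ disjoint from the $\xi$-links of $\tau$, and satisfies:

- **(P1)** there are $(c_i,\nu_i)\in\mathcal O_i$, for $i<2$, such that $(\nu_0,\nu_1)$ is a link of $\tau$ and $c_0^g,c_1^g\in\mathcal F_\tau$;
- **(P2)** for every $m\in[n,b)$ there is $(c,\nu)\in\mathcal O_0\cup\mathcal O_1$ with $(c\wedge[\nu,m])^g\in\mathcal F_\tau$.

Conditions (P1) and (P2) do not depend on the representative. Call the finitely many elements of $\mathcal F_\tau$ chosen to verify them *witnesses*. Each witness has a support $C_i\cup E_g$, which straddles no $\xi$-link disjoint from $E_g$.

Adding $(\xi+1)$-free rows to a support does not affect whether it straddles a $\xi$-link of $\tau$. So (I3) gives
$$x^h\in\Phi_\tau\iff x\in\Phi_{h\tau}\qquad\text{if }h\in\Gamma_E\text{ and }E\text{ is }(\xi+1)\text{-free in }\tau.\tag{3}$$

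Let $\mathbb S$ be the set of finite $q$ such that $q\subseteq\Phi_\tau$ for some $\tau$, ordered by reverse inclusion.

The next lemma is the key point. A support that does not straddle a link cannot detect that the link is being obeyed.

**Lemma 4.** Let $q\subseteq\Phi_\tau$ be finite, and fix supports and representatives showing this. Let $\Lambda$ be the set of $\xi$-links of $\tau$, and let $E$ be the set of their rows. Suppose $Z$ straddles no member of $\Lambda$.

Then there are $\bar p\in B^+$, a column map $\theta$ on $E$ changing no row of $Z$, and maps $g_C\in\Gamma_E$, one for each $C$ straddling no member of $\Lambda$, such that the following hold for every type $\sigma$ whose links include $\Lambda$.

1. If such a set $C$ supports $a\in B$, then $a^{g_C}\in\mathcal F_\sigma\iff a\in\mathcal F_{\theta\sigma}$.
2. Suppose that $\sigma$ is at least as high as $\tau$, and that its $\xi$-links avoid the fixed sets $E_g$ and are not straddled by the fixed supports. If $\bar p\in\mathcal F_\sigma$, then $q\subseteq\Phi_{\theta\sigma}$.

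*Proof.* If $\Lambda=\emptyset$, then $q$ contains no promises; use identity maps and $\bar p=\bigwedge q$. Otherwise let $b$ be the height of $\tau$, and let $K\subseteq\omega^E$ be the set of columns obeying every link in $\Lambda$.

Suppose $D\subseteq E$ straddles no member of $\Lambda$. Then every element of $\omega^D$ has infinitely many extensions in $K$. To see this, give each row of the nonempty set $E\setminus D$ the parity that $\Lambda$ assigns to it. Every link has one whole side in $E\setminus D$, so every link is obeyed.

Applying this to $D=E\cap Z$, choose a bijection $t:\omega^E\to K$ that preserves the coordinates in $E\cap Z$. Now let $C$ straddle no member of $\Lambda$, and put $D=C\cap E$. The maps $x\mapsto x{\restriction}D$ and $x\mapsto t(x){\restriction}D$ both have countably infinite fibres over every point of $\omega^D$. Hence there is a permutation $t_C$ of $\omega^E$ with $t_C(x){\restriction}D=t(x){\restriction}D$ for all $x$.

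Let $\theta$ apply $t$, and let $g_C$ apply $t_C$, to every column $m\ge b$. Both leave earlier columns unchanged. Then $g_C=_C\theta$ and $\theta\tau=\tau$.

By coherence, $E$ is $\xi$-free in $\sigma$. The types $g_C\sigma$ and $\theta\sigma$ differ only on rows in $E\setminus C$, so $\theta\sigma=hg_C\sigma$ for some $h\in\Gamma_{E\setminus C}$. Since $a^h=a$, two applications of (I3) give
$$a^{g_C}\in\mathcal F_\sigma\iff a\in\mathcal F_{g_C\sigma}\iff a\in\mathcal F_{\theta\sigma}.$$
This proves part 1.

List the members of $q\cap B$ and the witnesses for the promises in $q$ as $a_1,\dots,a_k$, with supports $C^1,\dots,C^k$. Put $\bar p=\bigwedge_j a_j^{g_{C^j}}$. Part 1 with $\sigma=\tau$ gives $\bar p\in\mathcal F_\tau$, so $\bar p\ne0$.

Under the hypotheses of part 2, all the $a_j$ belong to $\mathcal F_{\theta\sigma}$. It remains only to check (P2) at the new columns $m\ge b$. Such a column of $\theta\sigma$ obeys the link $(\nu_0,\nu_1)$ from (P1). So $[\nu_i,m]\in\mathcal F^0_{\theta\sigma}\subseteq\mathcal F_{\theta\sigma}$ for some $i$. As $E_g$ avoids this link, $[\nu_i,m]^g=[\nu_i,m]$. Therefore $(c_i\wedge[\nu_i,m])^g\in\mathcal F_{\theta\sigma}$. ∎

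**Lemma 5.** Let $q\subseteq\Phi_\tau$ and $F\subseteq\kappa$ be finite.

1. Let $\mathcal A$ be predense in $B$, with a common $\xi$-local support $C$ straddling no $\xi$-link of $\tau$. There are $a\in\mathcal A$ and arbitrarily high types $\sigma$, with the same $\xi$-links as $\tau$, such that $F$ is $\xi$-free in $\sigma$ and $q\cup\{a\}\subseteq\Phi_\sigma$.
2. There are arbitrarily high types $\sigma$ such that $F$ is $(\xi+1)$-free in $\sigma$ and $q\subseteq\Phi_\sigma$. Given a demand $d$, we may also arrange that $\langle d,\mathrm{id},n\rangle\in\Phi_\sigma$, where $n$ is the height of $\sigma$.

*Proof.* (1) Apply Lemma 4 with $Z=\emptyset$. The set $\{a^{g_C}:a\in\mathcal A\}$ is predense, so choose $a\in\mathcal A$ with $\bar p\wedge a^{g_C}\ne0$. By (D), this element belongs to $\mathcal F_{\sigma'}$ for arbitrarily high $\sigma'$ in which $E\cup F$ is $\xi$-free. Replace the links of $\sigma'$ of colour $\ge\xi$ by $\Lambda$. This does not change $\mathcal F_{\sigma'}$. Now take $\sigma=\theta\sigma'$.

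(2) Enlarge $F$ so that it contains all the sets $E_g$, and so that $C\setminus F$ is $\xi$-small for each fixed support $C$. For each promise in $q$ and each $i<2$ in turn, apply part 1 to
$$\{c^g:(c,\nu)\in\mathcal O_i,\ \operatorname{dom}\nu\text{ avoids }F\text{ and all previously chosen patterns}\}.$$
This set is predense and is supported by $C_i\cup E_g$. Each time, add the chosen element to the condition and record its pattern. Do the same for the additional demand $d$, with $g=\mathrm{id}$.

The chosen patterns form pairwise disjoint $\xi$-links avoiding $F$. One more application of part 1, with $\mathcal A=\{1\}$, makes their rows and $F$ all $\xi$-free, at an arbitrarily large height. Now replace all links of colour $\ge\xi$ by the new ones, and call the resulting type $\sigma$.

The stage-$\xi$ filter is unchanged. No fixed support straddles a new link, and the new links avoid every $E_g$. They verify (P1), and (P2) still holds. For $\langle d,\mathrm{id},n\rangle$, condition (P2) is vacuous. ∎

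By Lemma 5(2) and (3), $\Gamma$ acts on $\mathbb S$, and hence on its Boolean completion. Let $\|x\|$ be the Boolean value that $x$ belongs to the union of the generic filter. For finite $q$, we have $\bigwedge_{x\in q}\|x\|\ne0$ if and only if $q\in\mathbb S$.

If $\mathcal A$ is any $\xi$-local predense subset of $B$, then $\{\|a\|:a\in\mathcal A\}$ is predense. Indeed, use Lemma 5(2) to move the $\xi$-links off the finite part of its support, and then use Lemma 5(1).

For $\xi$-local $a_1,\dots,a_k\in B$, we have
$$\{a_1,\dots,a_k\}\in\mathbb S\iff a_1\wedge\dots\wedge a_k\ne0.$$
The forward direction holds because the filters are proper. For the converse, use (D) and delete the $\xi$-links. Together with the previous paragraph this gives $\|\neg a\|=\neg\|a\|$. By (I1) and Sikorski's extension criterion, $a\mapsto\|a\|$ extends to an equivariant embedding of $B$. We identify $B$ with its image.

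Let $B_{\xi+1}$ be generated by all the $\|x\|$, and let $\mathcal F^{\xi+1}_\tau$ be the filter generated by $\{\|x\|:x\in\Phi_\tau\}$. This filter is proper. We have established (I1) and (I2). Requirement (I3) follows from (3), and (I4) follows from the definition of $\Phi_\tau$.

For (I5), let $p,F,Z$ be given, and take $q\in\mathbb S$ below $p$. Fix supports and representatives for its members. Choose a finite $F^*\supseteq F$ containing every $E_g$, such that $C\setminus F^*$ is $\xi$-small for every fixed support $C$. By Lemma 5(2), $q\subseteq\Phi_\tau$ for some $\tau$ in which $F^*$ is $(\xi+1)$-free. The set $Z$ has no pair of colour $\xi$, so Lemma 4 applies. It gives the reduction
$$\bigl(\bar p,\ E\cup F^*,\ \theta,\ \{\Lambda\subseteq L,\ F^*\text{ is }(\xi+1)\text{-free}\}\bigr).$$

This completes the construction.

**Lemma 6.** Let $d$ be a demand at an even stage $\xi$. Then $B_\lambda$ forces that for all but finitely many $m$ there is $(c,\nu)\in\mathcal O_0\cup\mathcal O_1$ with $c\wedge[\nu,m]$ in the generic filter.

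*Proof.* Put $s_n=\|\langle d,\mathrm{id},n\rangle\|$. By Lemma 5(2), the set $\{s_n:n<\omega\}$ is predense in $B_{\xi+1}$. For $m\ge n$, so is
$$\{\neg s_n\}\cup\{c\wedge[\nu,m]:(c,\nu)\in\mathcal O_0\cup\mathcal O_1\}.$$
Indeed, a condition containing the promise lies in some $\Phi_\sigma$ with $\sigma$ of height $>m$, and the witness for (P2) at $m$ also belongs to $\Phi_\sigma$. All these predense sets are supported by the $(\xi+1)$-small set $C_0\cup C_1$. By (I2), they remain predense in $B_\lambda$. ∎

## 5. The chain condition

Because the inclusions are not complete, limits of cofinality $\omega_1$ need an argument. We first improve reductions.

**Lemma 7.** In (I5) we may require that $p\wedge\bar p\ne0$.

*Proof.* Let $(\bar p,E,\theta,Q)$ reduce $p$ from $\delta$ to $\gamma$ over $(F,Z)$. We may assume that $\bar p=\bigwedge_{j<k}a_j$, with each $a_j$ being $\gamma$-local. Put $Y=E\setminus(F\cup Z)$. Choose $Y'$ of the same size, disjoint from $E$, $Z$ and the supports of the $a_j$. Let $h\in\Gamma_{Y\cup Y'}$ exchange the rows of $Y$ with those of $Y'$. By (I3),
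$$(\bar p^{\,h},\ E\cup Y',\ \theta h,\ Q)$$
is again a reduction. We show that $p\wedge\bar p^{\,h}\ne0$.

Each $a_j^h$ has a $\gamma$-local support disjoint from $Y$. This support meets the links of $Q$ only within $Z$, so it straddles none of them.

By (D), choose a sufficiently high $\tau$ with $\bar p\in\mathcal F^\gamma_\tau$ in which $E\cup Y'$ is $\gamma$-free. Adjust it so that it satisfies $Q$ and its links of colour $\ge\gamma$ are exactly those of $Q$. Since $\Gamma_{Y'}$ fixes $\bar p$, by (I3) we may also change its entries on $Y'$ so that $h\tau=\tau$. Then $\bar p^{\,h}\in\mathcal F^\gamma_\tau$.

The types $\tau$ and $\theta\tau$ differ only on $Y$, and $\Gamma_Y$ fixes $\bar p^{\,h}$. So $\bar p^{\,h}\in\mathcal F^\gamma_{\theta\tau}$. Applying (I4) to each $a_j^h$ gives $\bar p^{\,h}\in\mathcal F^\delta_{\theta\tau}$. The original reduction puts $p$ in the same proper filter. ∎

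A *$\delta$-box* is a tuple $(b,D,w,Q)$, where $D\subseteq\kappa$ is finite, $w\in\omega^{D\times b}$, and $Q$ is a specification on $D$ in $[0,\delta)$. A type *lies in* the box if it has height $b$, its array $v$ extends $w$, and it satisfies $Q$. The box *secures* $p$ if $p\in\mathcal F^\delta_\tau$ for every $\tau$ in it.

**Lemma 8.** Let $\delta\le\lambda$ and $n<\omega$. For $\alpha<\omega_1$, let $p_\alpha\in B_\delta^+$ and let $F_\alpha\subseteq\kappa$ be finite. There are an uncountable $X\subseteq\omega_1$, a number $b\ge n$, and $\delta$-boxes
$$O^i_\alpha=(b,D_\alpha,w^i_\alpha,R^i_\alpha)\qquad(\alpha\in X,\ i<2)$$
with $D_\alpha\supseteq F_\alpha$, such that:

1. both boxes secure $p_\alpha$ and assert that $F_\alpha$ is $\delta$-free;
2. $w^0_\alpha$ and $w^1_\alpha$ agree on $F_\alpha\times b$;
3. for $\alpha<\beta$ in $X$, some type lies in both $O^0_\alpha$ and $O^1_\beta$.

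In particular, $B_\delta$ is Knaster.

*Proof.* The last assertion follows from 1 and 3, since the filters are proper. We argue by induction on $\delta$, passing freely to uncountable sets of indices. For $\delta=0$, use the $\Delta$-system lemma.

Whenever we use reductions, we first thin out so that their height thresholds agree. We then apply the induction hypothesis with a lower bound above that threshold and above $n$.

**Case 1: $\delta=\gamma+1$, or $\delta$ is a limit and uncountably many $p_\alpha$ lie in one $B_\gamma$ with $\gamma<\delta$.**

Take reductions $(\bar p_\alpha,E_\alpha,\theta_\alpha,Q_\alpha)$ to $\gamma$ over $(F_\alpha,\emptyset)$, using (1) when $\delta$ is a limit. Any links or stems in $Q_\alpha$ belong to stage $\gamma$. We may assume that:

- the $E_\alpha$ form a $\Delta$-system;
- the links of the $Q_\alpha$ assign each root row the same parity, or none;
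- the $Q_\alpha$ specify the same stem, or none.

Then each $Q_\alpha\cup Q_\beta$ is satisfiable.

Apply the induction hypothesis at $\gamma$ to $(\bar p_\alpha,E_\alpha)$, obtaining boxes $(b,D_\alpha,w^i_\alpha,R^i_\alpha)$. The boxes
$$(b,\ D_\alpha,\ \theta_\alpha w^i_\alpha,\ R^i_\alpha\cup Q_\alpha)$$
satisfy 1 and 2. By (S), their specifications are compatible as required in 3.

Thin out so that the $D_\alpha$ form a $\Delta$-system with root $D$, and so that $E_\alpha\cap D$ and $(\theta_\alpha w^0_\alpha){\restriction}(D\times b)$ are constant. Let $\alpha<\beta$. On the rows of $D\setminus E_\alpha$ the arrays are unchanged, so they still agree. On the rows of $D\cap E_\alpha$ we have $\theta_\alpha w^0_\alpha=\theta_\beta w^0_\beta=\theta_\beta w^1_\beta$. This proves 3.

**Case 2: $\operatorname{cf}\delta=\omega_1$.** This is the only remaining case.

Recursively choose a continuous strictly increasing sequence $\langle\gamma_\alpha:\alpha<\omega_1\rangle$ cofinal in $\delta$, and a continuous increasing sequence of countable sets $Z_\alpha\subseteq\kappa$, such that $Z_\alpha$ has no pair of colour in $[\gamma_\alpha,\delta)$. At each limit $\alpha$, do the following.

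- Choose $\delta_\alpha\in[\gamma_\alpha,\delta)$ with $p_\alpha\in B_{\delta_\alpha}$. Shrink $p_\alpha$ and enlarge $F_\alpha$ so that $p_\alpha$ is $(\delta_\alpha,F_\alpha)$-tame.
- By Lemma 7, take a reduction $(a_\alpha,E_\alpha,\theta_\alpha,Q_\alpha)$ of $p_\alpha$ from $\delta_\alpha$ to $\gamma_\alpha$ over $(F_\alpha,Z_\alpha)$, with $p_\alpha\wedge a_\alpha\ne0$. Keeping this inequality, shrink $a_\alpha$ and enlarge $E_\alpha$ so that $a_\alpha$ is $(\eta,E_\alpha)$-tame for some $\eta<\gamma_\alpha$.
- By Lemma 7 again, take a reduction $(a'_\alpha,E'_\alpha,\theta'_\alpha,Q'_\alpha)$ of $p_\alpha\wedge a_\alpha$ from $\delta_\alpha$ to $\gamma_\alpha$ over $(E_\alpha,Z_\alpha)$, with $a'_\alpha\wedge a_\alpha\ne0$. Shrink $a'_\alpha$ and enlarge $E'_\alpha$ so that $a'_\alpha\le a_\alpha$ and $a'_\alpha$ is $(\eta,E'_\alpha)$-tame for some $\eta<\gamma_\alpha$.
- Ensure that $Z_{\alpha+1}\supseteq E'_\alpha$ and $\gamma_{\alpha+1}>\delta_\alpha$.

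By Fodor's lemma there is one $\gamma<\delta$ such that, for uncountably many $\alpha$, we have $\gamma<\gamma_\alpha$, the element $a_\alpha$ is $(\gamma,E_\alpha)$-tame, and $a'_\alpha$ is $(\gamma,E'_\alpha)$-tame. Apply the induction hypothesis at $\gamma$ to $(a'_\alpha,E'_\alpha)$, obtaining boxes $(b,D_\alpha,w^i_\alpha,R^i_\alpha)$. Define
$$
\begin{aligned}
O^0_\alpha&=\bigl(b,D_\alpha,\theta'_\alpha w^0_\alpha,\ R^0_\alpha\cup Q'_\alpha\cup\{E'_\alpha\text{ is }\gamma_\alpha\text{-free},\ F_\alpha\text{ is }\delta\text{-free}\}\bigr),\\
O^1_\alpha&=\bigl(b,D_\alpha,\theta_\alpha w^1_\alpha,\ R^1_\alpha\cup Q_\alpha\cup\{E_\alpha\text{ is }\gamma_\alpha\text{-free},\ F_\alpha\text{ is }\delta\text{-free}\}\bigr).
\end{aligned}
$$
These specifications are satisfiable by (S).

A type $\sigma$ in $O^0_\alpha$ has the form $\theta'_\alpha\tau$, where $\tau$ lies in the corresponding $\gamma$-box. So $a'_\alpha\in\mathcal F^\gamma_\tau$. Applying (T), the reduction, and (T) again, we get successively
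$$a'_\alpha\in\mathcal F^{\gamma_\alpha}_\tau,\qquad p_\alpha\in\mathcal F^{\delta_\alpha}_\sigma,\qquad p_\alpha\in\mathcal F^\delta_\sigma.$$
The same argument works for $O^1_\alpha$, using $a_\alpha\ge a'_\alpha$ and the first reduction. This proves 1. Neither column map changes a row of $F_\alpha$, which gives 2.

For 3, thin out so that the $D_\alpha$ form a $\Delta$-system with root $D$, and so that $F_\alpha\cap D$ and $E_\alpha\cap D$ are constant. The rows changed by $\theta_\alpha$ or $\theta'_\alpha$ lie in the pairwise disjoint sets $E'_\alpha\setminus Z_\alpha$. After discarding finitely many indices, no row of $D$ is changed. Hence the arrays of $O^0_\alpha$ and $O^1_\beta$ agree on $D$ whenever $\alpha<\beta$.

The links specified by these two boxes fall into three groups.

| Source | Colours | Rows |
|---|---|---|
| $R^0_\alpha\cup R^1_\beta$ | below $\gamma$ | outside $E'_\alpha\cup E'_\beta$ |
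| $Q'_\alpha$ | in $[\gamma_\alpha,\delta_\alpha)$ | in $E'_\alpha\setminus E_\alpha$, hence outside $E_\beta$ |
| $Q_\beta$ | in $[\gamma_\beta,\delta_\beta)$ | in $E_\beta\setminus F_\beta$, hence outside $F_\alpha$ |

Each group is coherent and the groups use disjoint sets of rows, so their union is coherent. The three ranges of stages are disjoint, so the stems do not conflict. It remains to check that these links satisfy the freeness assertions.

- The assertions in $R^0_\alpha\cup R^1_\beta$ concern only the first group, which satisfies them.
- The other assertions of $O^1_\beta$ concern rows of $E_\beta$. The first two groups avoid $E_\beta$, and the third belongs to $O^1_\beta$ itself.
- The other assertions of $O^0_\alpha$ concern rows of $E'_\alpha$. The first group avoids $E'_\alpha$, and the second belongs to $O^0_\alpha$ itself. The only assertion reaching the colours of the third group concerns $F_\alpha$, which that group avoids.

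Thus some type lies in both boxes. ∎

## 6. Proof of Theorem 1

Force with $B_\lambda$, which is Knaster by Lemma 8, and let $G$ be generic. Since $|B_\lambda|=\kappa=\kappa^{\aleph_0}$, we have $\mathfrak c\le\kappa$ in $V[G]$.

Every element of $B_\lambda$ has a countable support, and every countable set of rows is $\xi$-small for all sufficiently large $\xi<\lambda$. So every countable subset of $B_\lambda$ is a $\xi$-local subset of $B_\xi$ for all large $\xi$. If it is predense in $B_\lambda$, it is also predense in the subalgebra $B_\xi$. By the ccc, every real of $V[G]$ therefore has a name that is $\xi$-local for all large $\xi$.

### Cardinal characteristics

For odd $\xi$, the predense sets deciding initial segments of $\dot z_\xi$ have empty support. By (I2), they define a real $z_\xi\in V[G]$.

If $f$ is a $\xi$-local name, then $\{e(f,n):n<\omega\}$ is local and predense in $B_{\xi+1}$. By (I2), $G$ meets it, so $z_\xi$ eventually dominates the value of $f$. Thus each real is dominated by $z_\xi$ for all large odd $\xi$, and $\mathfrak b=\mathfrak d=\lambda$.

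Similarly, let $\dot\varphi$ be a $\xi$-local name for a map $2^{<\omega}\to2^{<\omega}$ with $t\subseteq\dot\varphi(t)$ for all $t$. A Hechler stem can be extended with any prescribed parities. Hence the elements
$$[\![\dot\varphi(t)=s\bmod 2]\!]\wedge[\![s\subseteq\dot z_\xi]\!]$$
form a local predense set in $B_{\xi+1}$, and $G$ meets it. It follows that each meagre subset of $2^\omega$ in $V[G]$ omits $z_\xi\bmod2$ for all large odd $\xi$. So $\operatorname{non}(\mathcal M)\le\lambda\le\operatorname{cov}(\mathcal M)$.

The standard identities (see [B])
$$\operatorname{add}(\mathcal M)=\min\{\mathfrak b,\operatorname{cov}(\mathcal M)\},\qquad\operatorname{cof}(\mathcal M)=\max\{\mathfrak d,\operatorname{non}(\mathcal M)\}$$
now give $\operatorname{add}(\mathcal M)=\operatorname{cof}(\mathcal M)=\lambda$.

### Property $(\dagger)$

Let $x_m(r)$ be the unique $i<2$ such that $\{y:y(r,m)\equiv i\pmod 2\}\in G$. Suppose that $p$ forces $\dot W$ to be an ultrafilter for which $(\dagger)$ fails.

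In $V$, recursively choose pairwise disjoint countably infinite sets $A_\alpha\subseteq\kappa$, for $\alpha<\lambda^+$, and names $\dot N_\alpha$ for nowhere dense subsets of $2^{A_\alpha}$, such that
$$p\Vdash\dot X_\alpha:=\{m:\dot x_m{\restriction}A_\alpha\in\dot N_\alpha\}\in\dot W.$$
At step $\alpha$, apply the failure of $(\dagger)$ to $Z=\bigcup_{\beta<\alpha}A_\beta$. By the ccc, the resulting countable set is forced to be contained in a countable ground-model set $A_\alpha$ disjoint from $Z$. Pull the nowhere dense set back to $2^{A_\alpha}$, and let $\dot N_\alpha$ be empty below $\neg p$.

If $N\subseteq2^{A_\alpha}$ is nowhere dense and $F\subseteq A_\alpha$ is finite, then some pattern with domain in $A_\alpha\setminus F$ has no extension in $N$. To find one, extend a pattern successively to deal with each of the finitely many assignments on $F$. For each such $F$, choose a maximal antichain deciding such a pattern for $\dot N_\alpha$. Let $\mathcal O_\alpha$ be the countable set of all resulting pairs $(c,\nu)$. Then
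$$(c,\nu)\in\mathcal O_\alpha\quad\Longrightarrow\quad c\wedge[\nu,m]\Vdash m\notin\dot X_\alpha.\tag{4}$$

Choose a countable $C_\alpha\supseteq A_\alpha$ supporting all these elements $c$. Since $\lambda^{\aleph_0}=\lambda$, we may pass to $\lambda^+$ indices and assume that:

- for one even $\xi<\lambda$, every $C_\alpha$ is $\xi$-small and all the elements $c$ lie in $B_\xi$;
- the $C_\alpha$ form a $\Delta$-system whose root $R$ is disjoint from every $A_\alpha$.

By $(*)$, there are $\alpha\ne\beta$ such that every pair between $C_\alpha\setminus R$ and $C_\beta\setminus R$ has colour $\xi$. Then $(C_\alpha,\mathcal O_\alpha,C_\beta,\mathcal O_\beta)$ is a demand at stage $\xi$. By Lemma 6 and (4), $\dot X_\alpha\cap\dot X_\beta$ is forced to be finite. But $p$ forces both sets into the nonprincipal ultrafilter $\dot W$, a contradiction. This proves $(\dagger)$.

### The consequences

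Work in $V[G]$. Let $W$ be an ultrafilter, and take $Z$ as in $(\dagger)$. For any countably infinite $A\subseteq\kappa\setminus Z$, the map $m\mapsto x_m{\restriction}A$ shows that $W$ is not nowhere dense.

For $r\in\kappa\setminus Z$, let $Y_r$ be whichever of the sets $\{m:x_m(r)=0\}$ and $\{m:x_m(r)=1\}$ belongs to $W$. Suppose that $X\in W$ is a pseudointersection of $\{Y_r:r\in A\}$ for some countably infinite $A\subseteq\kappa\setminus Z$. Then $\langle x_m{\restriction}A:m\in X\rangle$ converges, so its range is nowhere dense. This contradicts $(\dagger)$.

In particular, the map $r\mapsto Y_r$ is finite-to-one, so $\mathfrak c=\kappa$. The sets $Y_r$ then witness that $W$ is Tukey-top and is not a P-point. ∎

## 7. A remaining problem

It is open whether there can be neither P-points nor Q-points. Such a model must satisfy $\aleph_1<\mathfrak d<\mathfrak c$, and Theorem 1 shows that these inequalities do not imply the existence of a P-point. It does not settle that problem. Our models satisfy $\operatorname{cov}(\mathcal M)=\mathfrak d$, which implies that Q-points exist [C]. All of these Q-points are Tukey-top.

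## References

- **[B]** A. Blass, *Combinatorial cardinal characteristics of the continuum*, in Handbook of Set Theory, Springer, 2010.
- **[BW]** T. Benhamou and F. Wu, *Diamond principles and Tukey-top ultrafilters on a countable set*, Topology Appl. 381 (2026), 109739; arXiv:2404.02379.
- **[C]** R. M. Canjar, *On the generic existence of special ultrafilters*, Proc. Amer. Math. Soc. 110 (1990).
- **[CG]** D. Chodounský and O. Guzmán, *There are no P-points in Silver extensions*, Israel J. Math. 232 (2019); arXiv:1703.02082.
- **[CGV]** D. Chodounský, O. Guzmán and J. Verner, *An easy proof that there may be no P-points*, arXiv:2608.26454.
- **[CZ]** J. Cancino-Manríquez and J. Zapletal, *On the Isbell problem*, arXiv:2410.08699.
- **[DG]** A. Dow and O. Guzmán, *Ultrafilters in the random real model*, arXiv:2507.08346.
- **[DT]** N. Dobrinen and S. Todorcevic, *Tukey types of ultrafilters*, Illinois J. Math. 55 (2011).
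- **[HvM]** K. P. Hart and J. van Mill, *Problems on $\beta\mathbb N$*, arXiv:2205.11204.
- **[I]** J. R. Isbell, *The category of cofinal types. II*, Trans. Amer. Math. Soc. 116 (1965).
- **[K]** J. Ketonen, *On the existence of P-points in the Stone–Čech compactification of integers*, Fund. Math. 92 (1976).
- **[M]** D. Milovich, *Tukey classes of ultrafilters on $\omega$*, Topology Proc. 32 (2008).
- **[S]** S. Shelah, *There may be no nowhere dense ultrafilter*, in Logic Colloquium '95, Lecture Notes in Logic 11, 1998.
- **[W]** E. L. Wimmers, *The Shelah P-point independence theorem*, Israel J. Math. 43 (1982).
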